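\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bq}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\lb}{\label}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sub}[1]{\bigskip\centerline{\bf #1}\medskip}

\begin{document}

\title{Critical collapse of a massless scalar field: a proof of mass
scaling in asymptotically flat spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Critical collapse without a mass gap is proved for a class of
asymptotically flat, spherically symmetric initial data of the Einstein
equations coupled with a massless scalar field. The data are $P$ times a
fixed profile, which is smooth except on one sphere, where it is of class
$C^{1,\alpha}$ with $\alpha$ small. The field disperses for $P<P^{*}$, forms
a naked singularity for $P=P^{*}$, and forms a black hole for $P>P^{*}$. The
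final mass of the black hole lies between two constant multiples of
$(P-P^{*})^{\gamma}$. The exponent $\gamma=1/(2\alpha)+O(1)$ depends on
$\alpha$ and on no other feature of the profile. The critical solution
approaches Christodoulou's continuously self-similar solution with
$k^{2}=\alpha/(1+\alpha)$, which is shown to have one growing mode. A
disagreement with a recent stability claim for that solution is discussed.
\end{abstract}

\section*{I. INTRODUCTION}
\renewcommand{\theequation}{1.\arabic{equation}}
\setcounter{equation}{0}

A spherical pulse of massless scalar field disperses when it is weak
\cite{C86,C93} and forms a black hole when it is strong \cite{C91}. Choptuik
\cite{Ch93} explored the transition numerically, using families of data
labeled by a parameter $P$. He found that the solutions at the threshold
$P^{*}$ approach a universal self-similar spacetime, and that just above it
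the black hole mass behaves as $M_{BH}\propto(P-P^{*})^{\gamma}$, with
$\gamma\approx0.37$. The accepted explanation is that the critical solution
is a fixed point of a renormalization map with a single growing mode
\cite{KHA}. Reiterer and Trubowitz \cite{RT} proved that Choptuik's
spacetime exists, but did not treat its perturbations.

Analytic models of the scaling law have been built from exact solutions.
The Roberts solution gives $\gamma=1/2$ once it is cut off \cite{BONT},
although it has growing modes that this value does not take into account
\cite{Frolov}. Wang, Villas da Rocha and Santos \cite{WRS} obtained
$\gamma=1/2$ for a scalar field and $\gamma=1$ for a radiation fluid from
conformally flat solutions with continuous self-similarity (CSS). Their mass
is read off where the apparent horizon meets a chosen comoving sphere. No
exterior is constructed and, as they point out, their families do not
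represent critical collapse. They suggested that true critical collapse with
a nonstandard exponent could occur if analyticity is given up.

Rigorous results on the threshold are recent. Kehle and Unger \cite{KU}
showed that for charged Vlasov matter it can consist of extremal black holes,
whose mass is not small. Cicortas and Rodnianski \cite{CR} constructed
locally naked singularities that separate non-collapse from trapped surface
formation, for $C^{3}$ scalar field data on a bounded cone in $2+1$
dimensions. Their theorem contains no scaling law. In $3+1$ dimensions
Christodoulou \cite{C94} constructed CSS naked singularities, labeled by a
parameter $k$, from $C^{1,\alpha}$ data. Rougher perturbations turn them into
black holes \cite{C99,Li}. Whether any small perturbation makes them
disperse is posed as an open question in \cite{Li,Singh,Zheng}, and the
preprints \cite{Zheng,SZ} claim that for small $k$ they are stable at their
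own regularity. To our knowledge, no mass scaling law has been proved at a
threshold between dispersion and collapse of asymptotically flat scalar field
data.

In this paper we prove such a law. On an outgoing light cone with a regular
vertex and area radius $r$, we prescribe the scalar field, up to an
irrelevant constant, by
\bq
\lb{data}
\frac{d^{2}(r\phi)}{dr^{2}}=P\sqrt{\alpha}\,f(r),\qquad 0\le P\le2 .
\eq
The profile $f$ is smooth for $r\ne1$ and satisfies:
\begin{itemize}
\item[i)] $\left|f-\sgn(1-r)|1-r|^{\alpha-1}\right|\le
\frac12\delta\,|1-r|^{-1/2}$ for $0\le r\le2$;
\item[ii)] $f>0$ and $df/dr>0$ for $0\le r<1$;
\item[iii)] $|f|\le2$ for $2\le r\le3$, and $f=0$ for $r\ge3$.
\end{itemize}
An example is $\sgn(1-r)|1-r|^{\alpha-1}$ times a cutoff. These data are
asymptotically flat and have finite mass, and $\phi\in C^{1,\alpha}$. We
write $m$ for the mass function, and define $M_{BH}$ as half the limiting
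area radius of the event horizon.

\medskip
{\bf Theorem.} {\em There are $\delta>0$ and $\alpha_{0}>0$ such that for
each $0<\alpha<\alpha_{0}$ there is an exponent
\bq
\gamma(\alpha)=\frac{1}{2\alpha}+O(1)
\eq
with the following property. Every profile satisfying i)--iii) has a
threshold $P^{*}$, with $|P^{*}-1|\le0.05$, such that:

a) For $0\le P<P^{*}$ the solution is global and disperses. The center
exists for infinite proper time, every outgoing light ray reaches infinity,
and $m\to0$ at late times for each fixed $r$.

b) For $P=P^{*}$ a naked singularity forms. In its past the solution
approaches Christodoulou's CSS solution with $k^{2}=\alpha/(1+\alpha)$.

c) For $P^{*}<P\le2$ a black hole forms, and
\bq
\lb{law}
C_{1}(P-P^{*})^{\gamma}\le M_{BH}\le C_{2}(P-P^{*})^{\gamma},
\eq
where $C_{1},C_{2}>0$ depend only on $\alpha$.}
\medskip

Solutions are understood in Christodoulou's class of bounded variation
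\cite{C93}. In case a) the cusp of the data focuses at one central point.
The field gradient is unbounded there, as it would be in flat space, but
$2m/r\to0$ and the solution continues uniquely.

The proof carries out the renormalization scheme of \cite{KHA}. It uses the
blue shift found in \cite{C99} and its competition with H\"older regularity
at small $k$, which Singh \cite{Singh} studied for linear waves. The growing
mode comes from the feedback of the amplified wave on the blue shift. Its
existence contradicts the claim of \cite{Zheng,SZ}.

Section II constructs the renormalization map and determines the threshold
and the exponent. Section III establishes the global structure of the
solutions and bounds the final mass. Section IV discusses the result and the
disagreement just mentioned.

\section*{II. SOLUTIONS NEAR THE THRESHOLD}
\renewcommand{\theequation}{2.\arabic{equation}}
\setcounter{equation}{0}

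Throughout, $C$, $O(\cdot)$ and $\asymp$ involve constants that are
independent of $\alpha,\delta,f$ and $P$. A subscript $\alpha$ allows
dependence on $\alpha$. We first fix $\delta$ small, and then take $\alpha$
small.

\sub{A. The field equations}

We normalize $\phi$ so that $R_{ab}=2\phi_{,a}\phi_{,b}$, and use double null
coordinates in which the center is $u=v$. The initial cone is $u=-1$, with
$r=1+v$ on it, so the cusp travels along $v=0$. Put
$$
\lambda=r_{,v},\quad \nu=r_{,u}<0,\quad \lambda_{c}(u)=\lambda(u,u),\quad
\mu=\frac{2m}{r}=1-|\nabla r|^{2},\quad \kappa=\frac{\mu}{1-\mu}.
$$
Where $\lambda>0$, a prime denotes $d/dr$ along outgoing rays. A dot denotes
$d/ds$ along ingoing rays, with $s=-\ln r$. Define
$$
h=(r\phi)',\quad p=h_{,v},\quad \theta=r\phi'=h-\phi,\quad Q=r\theta,\quad
\zeta=-\dot\phi .
$$
We use the reduction of \cite{C86}, written in these coordinates. On each
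outgoing cone the pair $(\lambda,p)$ determines
\bq
\lb{constr}
\begin{gathered}
r=\int_{u}^{v}\lambda\,dv,\qquad \theta=\frac1r\int_{u}^{v}rp\,dv,\qquad
g=\exp\int_{0}^{r}\theta^{2}\frac{dr}{r},\\
\bar g=\frac1r\int_{0}^{r}g\,dr,\qquad
b=\frac{g-\bar g}{r}=\frac1{r^{2}}\int_{0}^{r}g\theta^{2}dr .
\end{gathered}
\eq
The metric is $-4\lambda_{c}\lambda g\,du\,dv+r^{2}d\Omega^{2}$, with
$\nu=-\lambda_{c}\bar g$ and $1-\mu=\bar g/g$. The field equations reduce to
$\lambda_{,u}=-W\lambda$ and $h_{,u}=W\theta$, where $W=\lambda_{c}b$.
Differentiating the second equation in $v$, we obtain the closed system
\bq
\lb{evol}
\lambda_{,u}=-W\lambda,\qquad p_{,u}=Wp+S,
\eq
where
\bq
\lb{SY}
S=\lambda_{c}\lambda\theta Y,\qquad
Y=b'-\frac br=\frac{g\theta^{2}-3rb}{r^{2}}.
\eq
Neither $W$ nor $S$ changes when $\lambda$ is multiplied by a constant. We
also need the local forms of the equations. Along outgoing rays,
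\bq
\lb{out}
Q'=rh',\quad 2m'=(1-\mu)\theta^{2},\quad (\ln|\nu|)'=\frac\kappa r,\quad
\Big(\ln\frac{|\nu|}{1-\mu}\Big)'=\frac{\theta^{2}}r ,
\eq
and along ingoing rays,
\bq
\lb{in}
\begin{gathered}
\dot\lambda=-\kappa\lambda,\qquad 2\dot m=-(1-\mu)r\zeta^{2},\qquad
\frac{d}{ds}\ln\frac{\lambda}{1-\mu}=-\zeta^{2},\\
\dot h=\kappa\theta,\qquad \dot\theta=\kappa\theta+\zeta,\qquad
\frac{dh'}{ds}=2\kappa h'+\frac{\theta}{r}\left[(1+\kappa)\theta^{2}-3\kappa\right].
\end{gathered}
\eq
By the Raychaudhuri equation, once $\lambda\le0$ on an outgoing ray it
remains so. We quote three further results.

(F1) If $h$ has bounded variation on the initial cone, there is a unique
maximal development of the same class. It is smooth in the domain of
dependence of a smooth initial segment containing the vertex \cite{C86,C93}.

(F2) Consider a first singular point whose past contains no trapped spheres.
Then $r$ cannot be bounded away from zero near it \cite{C93,Daf}. If it lies
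at the center, $h'$ cannot be bounded near it \cite{C86,C93}.

(F3) On an outgoing cone take two spheres $v_{a}<v_{b}$, with radii
$r_{a},r_{b}$ and masses $m_{a},m_{b}$, and let $x=r_{b}/r_{a}-1<1/2$. Suppose
that
\bq
\lb{crit}
\frac{2(m_{b}-m_{a})}{r_{b}}>\frac{x}{(1+x)^{2}}\Big[\ln\frac1{2x}+5-x\Big].
\eq
Then the solution cannot exist with $\lambda>0$ for $v\le v_{b}$ until the
radius on the ray $v_{b}$ has fallen below $3xr_{b}/(1+x)$ \cite{C91,AL}.

\sub{B. Evolution over one scale}

Let $e(v)=-\sgn(v)|v|^{\alpha-1}$. On the cone $u=-1$, $|v|\le1$, consider
data
\bq
\lb{state}
\lambda=\sigma\exp\ell(v),\qquad p=\sqrt\alpha\,[A\,e(v)+\varrho(v)],
\eq
where $\sigma$ and $A$ are constants. The pair $y=(\varrho,\ell)$ lies in the
Banach space of functions that are continuous for $v\neq0$, with norm
$$
\|y\|=\max\left\{\sup|v|^{1/2}|\varrho|,\ \sup|v|^{-1/2}|\ell|\right\}.
$$
We call $X=(A,y)$ the state and $\sigma$ its length scale. The data
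(\ref{data}) have $\sigma=1$, $A=P$ and $y=Py_{f}$, with
$\|y_{f}\|\le\delta/2$.

The renormalization map ${\cal R}:X\mapsto\tilde X$ evolves the data to
$u=-1/2$, restricts them to $|v|\le1/2$, and doubles both coordinates.

\medskip
{\bf Lemma 1.} {\em For complex states with $|A|<4$ and $\|y\|<1/2$, the map
${\cal R}$ is defined and has the form
\bq
\lb{map}
\tilde A=A\,2^{\alpha G(A,y)},\qquad \tilde y=\Pi y+\alpha N(A,y),\qquad
\tilde\sigma\tilde A=2^{-1-\alpha}\sigma A .
\eq
Here $\Pi$ is linear with $\|\Pi\|\le2^{-1/2}$. The maps $G$ and $N$ are
holomorphic and bounded by $C$, with $N(0,0)=0$ and}
\bq
\lb{G}
G(A,0)=A^{2}-1+O(\alpha).
\eq

{\em Proof.} We seek a solution of the form (\ref{state}) for
$-1\le u\le-1/2$, $u\le v\le1$, with $\sigma,A,\varrho,\ell$ depending on
$u$. With $W_{0}=W(u,0)$, Eq.~(\ref{evol}) is solved by
\bq
\lb{sys}
\begin{gathered}
\sigma_{,u}=-W_{0}\sigma,\qquad A_{,u}=W_{0}A,\qquad \ell_{,u}=W_{0}-W,\\
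\varrho_{,u}=W\varrho+A(W-W_{0})e+\alpha^{-1/2}S .
\end{gathered}
\eq
The first equation decouples, so we set $\sigma=1$ when estimating $W$ and
$S$.

Suppose that $|A|\le5$ and $\|y\|\le1$. Then ${\rm Re}\,\lambda$ has a
positive lower bound, and $|r|\asymp v-u$. With $L=1+|\ln|v||$ we claim that
\bq
\lb{theta}
|\theta|\le C\sqrt\alpha\,(v-u)L .
\eq
For $v<0$ this follows from $|p|\le C\sqrt\alpha/|v|$. For $v>0$, replace $r$
by $r(u,0)$ in the integral $\int rp\,dv$, which costs $O(\sqrt\alpha)$. The
claim then follows from
$$
\Big|\int_{u}^{v}e\,dv\Big|=\frac{\left||u|^{\alpha}-v^{\alpha}\right|}{\alpha}
\le\Big|\ln\frac{|u|}{v}\Big| .
$$
Inserting (\ref{theta}) into (\ref{constr}) and (\ref{SY}) gives
\bq
\lb{est}
|g-1|\le C\alpha,\quad |b|,|W|\le C\alpha(v-u),\quad |W_{,v}|\le C\alpha L^{2},
\quad |S|\le C\alpha^{3/2}L^{3}.
\eq
In particular $|W-W_{0}|\le C\alpha|v|L^{2}$. The right-hand sides of the
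equations for $(A,y)$ are therefore $O(\alpha)$ in norm.

The integrated form of these equations is thus a holomorphic map that sends
the ball of radius $1/2$ about the constant path into the ball of radius
$C\alpha$. By Cauchy's estimate it is a contraction on the ball of radius
$1/4$. Its fixed point is the solution. It depends holomorphically on the
data and is real for real data.

Doubling the coordinates replaces $\sigma$ by $\sigma/2$, $A$ by
$2^{-\alpha}A$, and $y$ by $\Pi y=(\frac12\varrho(v/2),\ell(v/2))$. Since
$\sigma A$ is conserved by (\ref{sys}), we obtain (\ref{map}) with
$$
G=-1+\frac1{\alpha\ln2}\int_{-1}^{-1/2}W_{0}\,du .
$$
If $y=0$ initially, then $y=O(\alpha)$ throughout the step. For $v<0$, put
$x=1-v/u$ and use $|v|^{\alpha}=1+O(\alpha L)$. This gives
$$
\theta=\sqrt\alpha\left[A\theta_{0}(x)+O(\alpha L^{2})\right],\qquad
\theta_{0}=-\frac{\ln(1-x)}x-1 .
$$
Now $\int_{0}^{1}\theta_{0}^{2}dx=\pi^{2}/3-2(\pi^{2}/6)+1=1$. Hence
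\bq
\lb{W0}
W_{0}=\frac{\alpha A^{2}}{|u|}+O(\alpha^{2}),
\eq
which proves (\ref{G}). $\Box$

\sub{C. The threshold and the exponent}

From now on states are real. Let $X_{n}(P)=(A_{n},y_{n})$ be the $n$th
iterate of the data (\ref{data}), and $\sigma_{n}$ its length scale. It
describes the cone $u=-2^{-n}$ for $|v|\le2^{-n}$. Define
$$
{\cal B}=\{0\le A\le3,\ \|y\|\le\delta\},\qquad
{\cal W}={\cal B}\cap\{|A-1|\le0.1\}.
$$

{\bf Lemma 2.} {\em The map ${\cal R}$ has a unique fixed point $X_{*}$ in
${\cal W}$. There is $P^{*}$, with $|P^{*}-1|\le0.05$, such that for
$P\le P^{*}$ the orbit stays in ${\cal B}$. It tends to $0$ if $P<P^{*}$ and
to $X_{*}$ if $P=P^{*}$. For $P>P^{*}$ there is a first $n$ with $A_{n}\ge2$.
The states $X_{0},\dots,X_{n}$ then lie in ${\cal B}$, and
\bq
\lb{scale}
\sigma_{n}\asymp_{\alpha}(P-P^{*})^{\gamma},\qquad
\gamma=\frac{(1+\alpha)\ln2}{\ln\Lambda}.
\eq
Here $\Lambda=1+2\alpha\ln2+O(\alpha^{2})$ is the expanding eigenvalue of
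$D{\cal R}(X_{*})$.}

\medskip
{\em Proof.} By (\ref{map}) the bound $\|y\|\le\delta$ is preserved. Cauchy's
estimates bound the first two derivatives of $G$ and $N$ on ${\cal B}$. They
also give $G=A^{2}-1+O(\alpha+\|y\|)$ and $G_{,A}=2A+O(\alpha+\|y\|)$. Thus
\bq
\lb{drift}
G\ge0.05\ \mbox{ for }A\ge1.05,\qquad G\le-0.05\ \mbox{ for }A\le0.95 .
\eq
The blocks of $J=D{\cal R}$ satisfy
\bq
\lb{jac}
\begin{gathered}
J_{AA}=1+\alpha\ln2\,\left[3A^{2}-1+O(\alpha+\|y\|)\right],\\
\|J_{Ay}\|,\|J_{yA}\|\le C\alpha,\qquad \|J_{yy}\|\le3/4 .
\end{gathered}
\eq

We apply the standard invariant cone argument. The difference
$(\Delta A,\Delta y)$ of two states is propagated by the average of $J$ over
the segment joining them. Its slope $z=\Delta y/\Delta A$ obeys
\bq
\lb{slope}
\tilde z=\frac{J_{yA}+J_{yy}z}{J_{AA}+J_{Ay}z},\qquad
\frac{\Delta\tilde A}{\Delta A}=J_{AA}+J_{Ay}z .
\eq
The first map sends the ball $\|z\|\le\delta$ into itself with Lipschitz
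constant at most $4/5$. On this ball the second expression is positive, and
it is at least $1+\alpha/2$ if both states lie in ${\cal W}$. Any two
members of our family have $\|z\|\le\delta$ initially.

Consider the set of $P$ whose orbit reaches $A<0.9$, and the set whose orbit
reaches $A>1.1$. They are open and nonempty, and disjoint by (\ref{drift}).
So the orbit of some $P^{*}$ stays in ${\cal W}$, and by (\ref{drift}) it has
$|A_{n}-1|\le0.05$ for all $n$. For $P\ne P^{*}$ the difference
$d_{n}=A_{n}(P)-A_{n}(P^{*})$ keeps its sign and grows geometrically until
the orbit leaves ${\cal W}$. If $P<P^{*}$ it leaves downwards, and
$A_{n}\to0$ by (\ref{drift}). Then $y_{n}\to0$ also, because
$\|y_{n+1}\|\le\frac34\|y_{n}\|+C\alpha A_{n}$. If $P>P^{*}$ it leaves
upwards, and reaches $2\le A\le3$ in at most $C/\alpha$ further steps.

Two orbits that stay in ${\cal W}$ forever must satisfy
$|\Delta A_{n}|\le\|\Delta y_{n}\|/\delta$ for all $n$, since otherwise they
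would separate. Then (\ref{jac}) gives
$\|\Delta y_{n+1}\|\le\frac45\|\Delta y_{n}\|$. Comparing the critical orbit
with its own shift, we see that it converges to a fixed point $X_{*}$ with
error $O((4/5)^{n})$. The same estimate shows that $X_{*}$ is unique in
${\cal W}$, and so independent of $f$.

By (\ref{map}), $y_{*}=O(\alpha)$ and $G(X_{*})=0$, so $A_{*}=1+O(\alpha)$.
For $J=D{\cal R}(X_{*})$ the slope map has a fixed point $z_{*}=O(\alpha)$.
The vector $(1,z_{*})$ is an eigenvector, with eigenvalue
$\Lambda=J_{AA}+J_{Ay}z_{*}=1+2\alpha\ln2+O(\alpha^{2})$.

Finally let $P>P^{*}$, and let $n_{1}$ be the first index at which the orbit
is outside ${\cal W}$. Then $d_{n_{1}}\asymp1$. For $j<n_{1}$ the averaged
Jacobian differs from $D{\cal R}(X_{*})$ by $O(\eta_{j})$, where
$\eta_{j}=(4/5)^{j}+d_{j}$. Geometric growth of $d_{j}$ gives
$\sum_{j<n_{1}}\eta_{j}\le C_{\alpha}$. From (\ref{slope}),
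$$
\|z_{j+1}-z_{*}\|\le\tfrac45\|z_{j}-z_{*}\|+C\eta_{j},\qquad
\Big|\ln\frac{d_{j+1}}{\Lambda d_{j}}\Big|\le C(\eta_{j}+\|z_{j}-z_{*}\|).
$$
Summing these inequalities yields
$\Lambda^{n_{1}}(P-P^{*})\asymp_{\alpha}1$. Since $n-n_{1}\le C/\alpha$ and
$\sigma_{n}A_{n}=2^{-(1+\alpha)n}P$, Eq.~(\ref{scale}) follows. $\Box$

\medskip
To identify $X_{*}$, stop the evolution of Lemma 1 at $u=-1/q$, with
$1\le q\le2$, and rescale by $q$. The resulting map commutes with ${\cal R}$
and sends $X_{*}$ into ${\cal W}$. By uniqueness it fixes $X_{*}$. The
solution generated by $X_{*}$ therefore has CSS and a regular center, and a
dilation changes its scalar field by a constant.

Equation (\ref{sys}) now gives $W_{0}=\alpha/|u|$ and
$r(u,0)\propto|u|^{1+\alpha}$. Since $W=\kappa|\nu|/r$, we have
$\kappa=\alpha/(1+\alpha)$ on $v=0$. There $\phi=-k\ln r+{\rm const}$ for some
$k$, and $\dot\mu=0$ in (\ref{in}) implies $\kappa=k^{2}$. A CSS solution with
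a regular center is determined by $k$ up to the past light cone of its
singularity \cite{C94}. Hence in $v\le0$ this is Christodoulou's solution
with
\bq
\lb{k}
k^{2}=\frac{\alpha}{1+\alpha}.
\eq

\section*{III. GLOBAL PROPERTIES OF THE SOLUTIONS}
\renewcommand{\theequation}{3.\arabic{equation}}
\setcounter{equation}{0}

The iteration describes only a shrinking region around the origin
$u=v=0$. We first estimate the solution outside this region, then treat the
three cases of the theorem, and finally bound the mass. We write
$\epsilon=\sqrt\alpha$.

\sub{A. The exterior region}

Suppose that $X_{0},\dots,X_{n}\in{\cal B}$, and put $v_{0}=2^{-n}$. Let
$\Sigma$ be the curve made of the segment $u=-v$, $v_{0}\le v\le1$, and the
part $v\ge1$ of the initial cone. We label the ingoing rays $v\ge v_{0}$ by
the advanced time
$$
t(v)=\sigma_{n}+\int_{v_{0}}^{v}\lambda_{\Sigma}\,dv ,
$$
where $\lambda_{\Sigma}$ is the value of $\lambda$ on $\Sigma$. We have
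$1/4\le\sigma_{j+1}/\sigma_{j}\le1/2$, so $r\asymp\sigma_{j}\asymp t$ on the
part of $\Sigma$ covered by step $j$. Equations (\ref{theta}), (\ref{est}) and
condition iii) then give
\bq
\lb{sigma}
r\asymp t,\qquad|\theta|\le C\epsilon,\qquad\mu\le C\epsilon^{2},\qquad
|h'|\le C\epsilon/t\qquad\mbox{on }\Sigma .
\eq

Let $0\le M\le\epsilon\sigma_{n}$ and $r_{0}=BM$, where $B$ is a large
absolute constant chosen below. Let ${\cal D}$ be the part of the development
to the future of $\Sigma$ in which $v\ge v_{0}$ and $r\ge r_{0}$. For $M=0$
the next lemma is a small-amplitude estimate that does not require small
total variation, in the spirit of \cite{LOY}.

\medskip
{\bf Lemma 3.} {\em Suppose that on the parts $v=v_{0}$ and $r=r_{0}$ of the
boundary of ${\cal D}$,
\bq
\lb{H}
|Q|\le C\Big(\sqrt{Mr_{0}}+\frac{\epsilon r^{2}}t\Big),\qquad
m\le C\Big(M+\frac{\epsilon^{2}r^{3}}{t^{2}}\Big),
\eq
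with $C$ independent of $B$. Then (\ref{H}) holds throughout ${\cal D}$ with a
larger constant, and there
\bq
\lb{H2}
\tfrac12\lambda_{\Sigma}\le\lambda\le\lambda_{\Sigma},\qquad
|h'|\le C\Big(\frac\epsilon t+\frac{M^{2}}{r^{3}}\Big).
\eq
The same is true if ${\cal D}$ is cut off at a given value of $u$ or $v$.}

\medskip
{\em Proof.} Let $w=\sqrt{M/r}+\epsilon r/t$, so that
$w\le B^{-1/2}+C\epsilon$. We argue by continuity, assuming that
$|\theta|\le Kw$ and $\mu\le K^{2}w^{2}$. The constant $K$ is chosen first,
then $B\ge K^{3}$ large, and then $\alpha$ small.

On each ingoing ray $\int\kappa\,ds\le CK^{2}(B^{-1}+\epsilon^{2})\le\ln2$.
This proves the bound on $\lambda$. Integrating the last equation of
(\ref{in}) from $\Sigma$ gives
\bq
\lb{hp}
|h'|\le\frac{C\epsilon}t+C\int_{r}^{Ct}|\theta|(\theta^{2}+\mu)\frac{dr}{r^{2}}
\le\frac{C\epsilon}t+\frac{CK^{3}M^{3/2}}{r^{5/2}},
\eq
where the integral runs along the ray up to $\Sigma$.

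An outgoing ray enters ${\cal D}$ through $\Sigma$, $v=v_{0}$ or $r=r_{0}$.
At its entry point (\ref{H}) holds, by (\ref{sigma}) or by hypothesis. Along
the ray $dr\ge dt/2$ and $r/t\le C$. Hence every earlier value of $r/t$ is at
most $C$ times the present one. Integrating $Q'=rh'$, we find
$$
|Q|\le C\Big(1+\frac{K^{3}}B\Big)\sqrt{Mr_{0}}+\frac{C\epsilon r^{2}}t .
$$
Integrating $2m'\le Q^{2}/r^{2}$ then gives the second bound in (\ref{H}).
Thus $|\theta|\le Cw$ and $\mu\le Cw^{2}$, with $C$ independent of $K$ and
$B$. For large $K$ this improves the assumptions and closes the argument.

With $B$ now fixed, we have $|\theta|\le C(M/r+\epsilon r/t)$. Inserting this
and $\theta^{2}+\mu\le Cw^{2}$ into the integral in (\ref{hp}) gives
(\ref{H2}). $\Box$

\sub{B. The three final states}

{\bf Case a)} $P<P^{*}$. Since $X_{n}\to0$, for any $\eta>0$ some rescaled
state satisfies $|p|\le\eta|v|^{\alpha-1}$ and $|\lambda-1|\le\eta$, in units
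$\sigma_{n}=1$. We solve (\ref{evol}) on the whole triangle
$-1\le u\le v\le1$, in the ball $|p|\le2\eta|v|^{\alpha-1}$,
$|\lambda-1|\le1/2$. Put $d=|u|+|v|$ and
$$
\Theta=\eta\int_{u}^{v}|v|^{\alpha-1}dv\le C_{\alpha}\eta\,(v-u)\,d^{\alpha-1}.
$$
Then $|\theta|\le C\Theta$, $|g-1|\le C_{\alpha}\eta^{2}$ and
$|rb|\le C\Theta^{2}$. Hence $|W|\le C_{\alpha}\eta^{2}d^{2\alpha-1}$ and
$|S|\le C_{\alpha}\eta^{3}d^{3\alpha-2}$, so that
$$
\int|W|\,du\le C_{\alpha}\eta^{2},\qquad
\int|S|\,du\le C_{\alpha}\eta^{3}|v|^{\alpha-1}.
$$
For small $\eta$ the contraction argument of Lemma 1 applies. The solution
passes through the origin, and $\mu\to0$ there.

If $C_{\alpha}\eta\le\epsilon$, the same bounds give (\ref{H}) with $M=0$ on
the ray $v=v_{0}$. Lemma 3 with $M=0$ and (F2) now extend the solution to all
of $-1\le u\le v$. For $v\ge v_{0}$ we have $m\le C\alpha r^{3}/t^{2}$. Along
outgoing rays $dr\ge dt/2$, and the proper time at the center increases by
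$2\lambda_{c}dv\ge dt$. Since $t\to\infty$, part a) is proved.

\medskip
{\bf Case b)} $P=P^{*}$. Now $X_{n}\to X_{*}$. On $v=0$ we have $r\to0$ and
$\kappa\to k^{2}$ as $u\to0$. The sectional curvature $2m/r^{3}$ diverges and
$\mu$ does not tend to zero, so the origin is singular in the sense of
\cite{C93}.

For each $n$, apply Lemma 3 with $M=0$ in $u\le-v_{0}$, where every outgoing
ray enters through $\Sigma$. Together with (F2), it shows that all the rays
$u<0$ reach infinity, with $\mu\le C\alpha$. The radius $r(u,1)$ has a
positive lower bound, and $m$ is bounded by the total mass. So (\ref{out})
gives $|\nu(u,v)|\le C|\nu(u,1)|$ for $v\ge1$. The elapsed Bondi time
$2\lim_{v\to\infty}\int_{-1}^{0}|\nu|\,du$ is therefore finite. Null infinity
is incomplete and the singularity is naked. With (\ref{k}), this proves
part b).

\medskip
{\bf Case c)} $P>P^{*}$. Take $n$ as in Lemma 2, so that $2\le A_{n}\le3$. On
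the rescaled cone choose $v_{b}=-\exp(-1/\alpha)$ and $v_{a}=2v_{b}$. Between
these spheres $\mu=O(\alpha)$, and (\ref{constr}) gives
$$
\theta=\int_{-1}^{v}p\,dv+O(\epsilon)
=\frac{A_{n}}{\epsilon}\left(1-|v|^{\alpha}\right)+O(\epsilon).
$$
Since $4[1-\exp(-1)]^{2}>1.59$, we have $(1-\mu)\theta^{2}\ge3/(2\alpha)$
there. The left side of (\ref{crit}) is then at least
$\frac{3}{2\alpha}\frac{x}{1+x}$. As $x\asymp\exp(-1/\alpha)$, the right side
is at most $(\frac1\alpha+C)\frac{x}{1+x}$. So (\ref{crit}) holds. The radius
in (F3) is $r_{-}=3xr_{b}/(1+x)\asymp_{\alpha}\sigma_{n}$.

A naked singularity at the center could still end the development before a
trapped sphere appears. Condition ii) excludes this, by the following
maximum principle.

\medskip
{\bf Lemma 4.} {\em In $v<0$, as long as $\lambda>0$, we have $h'>0$ and
$h''>0$. Moreover, $\theta/r$ is nonnegative and increases along outgoing
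rays.}

\medskip
{\em Proof.} Equation (\ref{evol}) gives
$$
(h')_{,u}=\lambda_{c}(2bh'+\theta Y),\qquad
(h'')_{,u}=\lambda_{c}\left(3bh''+2b'h'+\theta'Y+\theta Y'\right).
$$
Suppose that $h'>0$ and $h''>0$ on a cone. Then $0\le\theta\le rh'/2$ by
(\ref{constr}), so $\theta'=h'-\theta/r\ge\theta/r$. From (\ref{SY}),
$$
(r^{3}Y)'=g\theta^{4}+2g\theta(r\theta'-\theta)\ge0 .
$$
Hence $Y\ge0$, $Y'\ge-3Y/r$ and $b'\ge Y$. It follows that
$$
2b'h'+\theta'Y+\theta Y'\ge2Y(h'-\theta/r)\ge0 .
$$
Thus $h'$ and $h''$ cannot decrease in $u$ while they are positive. They are
positive initially, and so they remain positive. $\Box$

\medskip
Let $u_{b}$ be the supremum of the values of $u$ up to which the solution
exists in $v\le v_{b}$ with $\lambda>0$ and $r(u,v_{b})>r_{-}/2$. The function
$\lambda$ decreases in $u$, and its limit as $u\to u_{b}$ has integral at
least $r_{-}/2$. So there is a ray $v_{c}\in(u_{b},v_{b})$ on which both
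$\lambda$ and $r$ stay away from zero. By (\ref{in}), $\int\kappa\,ds$ and
$\int\zeta^{2}ds$ are finite on this ray, and hence $\theta$ is bounded on it.

Lemma 4 now shows that $\theta/r$ is bounded for $v\le v_{c}$. Then
$\kappa/r^{2}$ is bounded by (\ref{constr}), and $h'$ is bounded by
(\ref{in}). By (F2) the solution extends through $u=u_{b}$, from the center
up to $v_{b}$.

By (F3), $r(u_{b},v_{b})\ge r_{-}$. The definition of $u_{b}$ and the
Raychaudhuri equation then force $\lambda(u_{b},v_{b})=0$. This marginally
trapped sphere lies in a black hole, and null infinity is complete
\cite{Daf}. The event horizon crosses $v=v_{b}$ at some $u\le u_{b}$, and its
radius does not decrease. Therefore
\bq
\lb{lower}
M_{BH}\ge r_{-}/2\asymp_{\alpha}\sigma_{n}.
\eq

\sub{C. The final mass of the black holes}

The radiation in $v>0$ carries a mass that does not vanish as $P\to P^{*}$.
We must show that almost none of it is captured. Keep $n$ as in Case c),
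set $M=\epsilon\sigma_{n}$ and $\tau=t/M\ge1/\epsilon$, and consider the curve
$$
\Gamma:\quad r=R(t)=M\tau^{1/3}.
$$
It satisfies $r_{0}\ll R\ll t$. On $\Gamma$ define the energy
\bq
E=R\left[\theta^{2}-\ln(1-\mu)\right]\ \ge\ R\theta^{2}+2m .
\eq

{\bf Lemma 5.} {\em Every ingoing ray $v\ge v_{0}$ reaches $r=r_{0}$. The
bounds (\ref{H}) and (\ref{H2}) hold in ${\cal D}$, and $E\le M$ on $\Gamma$.}

\medskip
{\em Proof.} We divide the argument into four steps.

{\em 1. Boundary values.} Let an ingoing ray start from a point with values
$m_{1},\theta_{1}$. While $r\ge4m_{1}$, Eq.~(\ref{in}) gives $m\le m_{1}$ and
$\int\kappa\,ds\le1$. The Cauchy--Schwarz inequality gives
$\int|\zeta|\,ds\le(4m_{1}/r)^{1/2}$. Hence
\bq
\lb{ray}
|\theta|\le C\left(|\theta_{1}|+\sqrt{m_{1}/r}\right).
\eq
Apply this to the ray $v=v_{0}$, starting from $\Sigma$. It gives
$m\le C\epsilon M$ and $r\theta^{2}\le C\epsilon M$. So (\ref{H}) holds on
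this ray, and initially $E\le C\epsilon M$.

Now assume that $E\le M$ up to some advanced time. Applying (\ref{ray}) from
$\Gamma$ gives (\ref{H}) on $r=r_{0}$, so Lemma 3 applies up to that time.
Since $\lambda\le0$ on $u=u_{b}$ for $v\ge v_{b}$, the region ${\cal D}$ lies
in $u<u_{b}<0$, where the center is regular. By (F2) the solution continues
as long as these bounds hold. It suffices to improve the bound on $E$.

For $r_{0}\le r\le R$, Lemma 3 gives $|Q|\le CM$ and $\kappa\le CM/r$. Along
$\Gamma$ put $\xi=dR/(\lambda\,dv)$. Then $0<\xi<1$ and
$|\nu|du=(1-\xi)\lambda\,dv$. Since $M^{2}/R^{3}=1/t$, we have along $\Gamma$
\bq
\lb{dh}
|dh|=\Big|h'+(1-\xi)\frac{\kappa\theta}R\Big|\lambda\,dv\le C\,\frac{dt}t .
\eq

{\em 2. An energy inequality.} Put $Z=\theta-(1-\xi)\zeta$, so that
$R\,d\phi=Z\lambda\,dv$ along $\Gamma$. By (\ref{out}) and (\ref{in}),
$$
\frac{2\,dm}{1-\mu}=\left[\theta^{2}-(1-\xi)\zeta^{2}\right]\lambda\,dv
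\le(2\theta Z-Z^{2})\lambda\,dv .
$$
Using $d\theta=dh-d\phi$ and $-\ln(1-\mu)\le\kappa$, we obtain
\bq
\lb{dE}
dE\le2Q\,dh-Z^{2}\lambda\,dv+\theta^{2}dR .
\eq
The last term integrates to at most $C\epsilon^{1/3}M$. For the first term,
the bound $|Q|\le CM$ alone would allow a logarithmic divergence. We
therefore show that $Q$ is small on average.

{\em 3. The mean value of $Q$.} Divide $\Gamma$ into consecutive arcs $I$ of
duration $T=M\tau^{4/9}$ in $t$, with $\tau$ taken at the start of each arc.
Then $R\le T\le t$. The wave equation says that the form
$$
\omega=r^{2}(\phi_{,v}dv-\phi_{,u}du)
$$
is closed. On $\Gamma$ it equals $(2Q-RZ)\lambda\,dv$. We replace $I$ by the
two null segments that join its ends through $r\le R$. They lie in $u<0<v$,
so they avoid the center, and on them $\lambda>0$ and $0\le m\le M$.

Consider first the parts of these segments with $r\ge r_{0}$. On the outgoing
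one $\omega=Q\,dr$. On the ingoing one
$\omega=d(rQ)-2Q\,dr-r^{2}\kappa\theta\,ds$. Both contribute $O(MR)$.

On the outgoing part with $r\le r_{0}$, the Cauchy--Schwarz inequality gives
$$
\Big|\int\omega\Big|\le r_{0}\Big(\int2m_{,v}\,dv\Big)^{1/2}
\Big(\int\frac{\lambda\,dv}{1-\mu}\Big)^{1/2}\le CM\sqrt{MT}.
$$
Here we used that $\lambda/(1-\mu)$ is at most its value on $\Gamma$ at the
same $v$, by (\ref{in}). The ingoing part obeys the same bound, because by
(\ref{out}) $|\nu|/(1-\mu)$ is at most its value on $\Gamma$ at the same $u$.
Altogether,
\bq
\lb{mean}
\Big|\int_{I}Q\lambda\,dv\Big|\le C\Big(MR+M\sqrt{MT}+R\int_{I}|Z|\,dt\Big).
\eq

{\em 4. Summation.} Along $\Gamma$ we have
$dQ=R\,dh-Z\lambda\,dv+\theta\,dR$. The oscillation of $Q$ on $I$ is thus at
most $CRT/t+\int_{I}|Z|dt$. Together with (\ref{mean}) this gives
$$
\sup_{I}|Q|\le C\Big(\frac{MR}T+M\sqrt{\frac MT}+\frac{RT}t+\int_{I}|Z|\,dt\Big).
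$$
By (\ref{dh}) and Young's inequality,
$$
\int_{I}\left(2Q\,dh-Z^{2}\lambda\,dv\right)\le
\frac{CT}t\Big(\frac{MR}T+M\sqrt{\frac MT}+\frac{RT}t+\frac{T^{2}}t\Big)
\le CM\int_{I}\tau^{-1/9}\,\frac{d\tau}\tau .
$$
The sum over all arcs is at most $C\epsilon^{1/9}M$. A final incomplete arc
contributes at most $CMT/t\le C\epsilon^{5/9}M$. So (\ref{dE}) yields
$E\le C\epsilon^{1/9}M\le M/2$ for small $\alpha$, and the argument closes.
$\Box$

\medskip
Every outgoing ray that meets ${\cal D}$ stays in it, has $dr\ge dt/2$, and
reaches infinity. The event horizon therefore lies in $r\le r_{0}$, and
\bq
\lb{upper}
M_{BH}\le\tfrac12B\epsilon\sigma_{n}.
\eq
Equations (\ref{lower}), (\ref{upper}) and (\ref{scale}) give the scaling law
(\ref{law}). This completes the proof of the theorem.

\section*{IV. CONCLUDING REMARKS}

We have proved that the families (\ref{data}) pass from dispersion to black
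hole formation at a single value of the amplitude, that the solution at this
value has a naked singularity, and that the black hole mass obeys a power
law. For fixed $\alpha$, the limiting self-similar solution and the exponent
are the same for all admissible profiles. The spacetimes are developments of
asymptotically flat data, so no matching is needed. The mass is that of the
event horizon after all accretion. The marginally trapped sphere of Case c)
has radius between $r_{-}$ and $r_{0}$, so its mass obeys the same law.

For the scalar field this confirms the expectation of \cite{WRS} that true
critical collapse with a nonstandard exponent occurs once analyticity is
dropped. It also shows that the matter model and the type of
self-similarity do not determine the exponent. One field with CSS gives
arbitrarily large values of $\gamma$, selected by the regularity of the data.

We return to the preprints \cite{Zheng,SZ}. They assert that all data near
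Christodoulou's, in a localized $C^{1,\alpha}$ topology, evolve to the same
naked singularity. The family obtained by multiplying his scalar field by a
constant $P$ near $1$ is given in \cite{Zheng} as an example. In our
variables this family is $(PA_{*},P\varrho_{*},\ell_{*})$ in $v\le0$, and the
evolution there does not depend on the data in $v>0$. Its slope is
$O(\alpha)$, so the proof of Lemma 2 applies with $P^{*}=1$. By the first part
of Case a), $2m/r\to0$ at the origin for every $P<1$. The two results are
therefore incompatible.

We have not located the step in \cite{Zheng,SZ} that is responsible, but the
origin of the growing mode can be checked directly. The amplitude of the cusp
obeys the exact equation $A_{,u}=W_{0}A$, and by (\ref{W0}) the blue shift
rate $W_{0}$ is quadratic in that amplitude. To leading order, Lemma 1 thus
says that the rescaled amplitude satisfies
$$
\frac{dA}{d\ln(1/|u|)}=\alpha A(A^{2}-1).
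$$
The equilibrium $A=1$ is unstable at the rate $2\alpha\approx2k^{2}$. For a
test field on the fixed background, $W_{0}$ does not respond to the
perturbation and this mode is neutral, in agreement with \cite{Singh}.

Our theorem requires $\alpha$ to be small, and it determines $M_{BH}$ only up
to a bounded factor. It does not cover smooth data, for which the exponent
$0.37$ remains a numerical result. Nor does it cover the radiation fluid,
for which \cite{WRS} conjectured critical collapse with $\gamma=1$.

\end{document}
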